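\documentclass[11pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\zin}{z_{\mathrm{in}}}
\newcommand{\zout}{z_{\mathrm{out}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Div}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title{\bf Exact Controllability for the Hypodissipative Navier--Stokes and Supercritical SQG Equations}
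\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Navier--Stokes and surface quasi-geostrophic (SQG) equations on the torus, with dissipation $(-\Delta)^{\alpha/2}$ for $0<\alpha<1$ and a control acting in an arbitrary open set. In this range the fractional heat equation is not null-controllable. We prove that both nonlinear equations are nevertheless globally controllable to zero, and to trajectories, in any time. More precisely, the states which can be reached from a given Sobolev datum by a control compactly supported in space and time are exactly those of Gevrey class $1/\alpha$. For the inviscid SQG equation, every Sobolev state can be reached.
\end{abstract}

\section{Introduction}

Let $\T^d=\R^d/2\pi\Z^d$ with $d\geq2$, and let $\Lambda=(-\Delta)^{1/2}$. This paper concerns the hypodissipative Navier--Stokes equations for a velocity $u\colon[0,T]\times\T^d\to\R^d$ and a pressure $p\colon[0,T]\times\T^d\to\R$,
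\begin{equation}\label{eq:NS}
\partial_tu+u\cdot\nabla u+\nabla p+\nu\Lambda^\alpha u=f,\qquad \Div u=0,
\end{equation}
and, when $d=2$, the surface quasi-geostrophic (SQG) equation for a scalar $\theta\colon[0,T]\times\T^2\to\R$,
\begin{equation}\label{eq:SQG}
\partial_t\theta+u\cdot\nabla\theta+\nu\Lambda^\alpha\theta=f,\qquad u=\nabla^\perp\Lambda^{-1}\theta .
\end{equation}
Negative powers of $\Lambda$ are defined to be zero on constants. We assume that $0<\alpha<1$, which for \eqref{eq:SQG} is the whole supercritical range. We write $y$ for the state of the system, so that $y=u$ in \eqref{eq:NS} and $y=\theta$ in \eqref{eq:SQG}. States of \eqref{eq:NS} are always divergence-free.

\subsection{The main result and comments}

Fix a non-empty open set $\omega\subset\T^d$, a time $T>0$, and a real number $r>d/2+1$. By a \emph{control} we mean a function $f\in C([0,T];H^r)$ whose support is a compact subset of $(0,T)\times\omega$. The exact controllability problem asks for which states $y_0,y_1\in H^r$ there are a control and a solution such that
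\begin{equation}\label{eq:goal}
y\in C([0,T];H^r),\qquad y(0)=y_0,\qquad y(T)=y_1 .
\end{equation}
The two basic cases are $y_1=0$ (null controllability) and $y_1$ equal to the final value of an unforced solution (controllability to trajectories).

For the Euler equations, exact controllability is due to Coron \cite{Coron} and Glass \cite{Glass}, who used the return method. For the Navier--Stokes equations with $\alpha=2$, global controllability to trajectories was proved on closed surfaces in \cite{CF}, on the torus in \cite{FI}, with Navier boundary conditions in \cite{CMS}, and recently with no-slip walls in \cite{HLZ,LLWZ}. The usual scheme in the viscous case is to approach the target by the return method and then to remove the remaining error by a local theorem for parabolic equations.

For $\alpha<1$ the linear theory behind the last step fails. The equation
\[
\partial_ty+\nu\Lambda^\alpha y=\mathbf 1_\omega f
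\]
is null-controllable when $\alpha>1$ \cite{MZ,Miller}. When $\alpha<1$ and $\omega$ is not dense, Koenig \cite{Koenig} proved that it is not null-controllable in any time. To our knowledge, it has remained open whether \eqref{eq:NS} and \eqref{eq:SQG} are null-controllable in this range, even for small data. We show that they are, and we identify all reachable states.

\begin{theorem}\label{th:main}
Let $0<\alpha<1$ and $\nu>0$, and let $y_0,y_1\in H^r$ be states of \eqref{eq:NS} or of \eqref{eq:SQG}. There exist a control and a solution satisfying \eqref{eq:goal} if and only if $y_1$ belongs to the Gevrey class
\begin{equation}\label{eq:gevrey}
G^{1/\alpha}=\bigl\{g: e^{\tau\Lambda^\alpha}g\in L^2(\T^d)\ \text{for some }\tau>0\bigr\}.
\end{equation}
The control may then be chosen in $C([0,T];C^\infty)$. In particular, one may take $y_1=0$, or $y_1=\tilde y(T)$ for any unforced solution $\tilde y\in C([0,T];H^r)$.

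For \eqref{eq:SQG} with $\nu=0$, a control and a solution satisfying \eqref{eq:goal} exist for all $y_0,y_1\in H^r$.
\end{theorem}

Thus the reachable set depends neither on $y_0$, nor on $T$, nor on $\omega$. The data may be large, and the unforced solution starting from $y_0$ need not exist up to time $T$. The condition \eqref{eq:gevrey} is necessary because a control vanishes near $t=T$ and the unforced equation is smoothing. The substance of the theorem is its sufficiency.

We use a large background flow which carries every particle through $\omega$. Seen from the particles, the control region then moves, and moving controls are known to restore null controllability for some linear equations with local operators \cite{MRR,CRZ}. Two difficulties arise here.

The first is that $\Lambda^\alpha$ is nonlocal, so a localized piece of the solution does not stay localized. The part which leaks out must be cancelled exactly, and this requires solving the equation backward in time. We show that the leakage has a larger Gevrey radius than the piece it came from, and that this gain pays for the backward solve. The gain follows from an ordinary energy estimate, performed in coordinates in which the piece is slightly dilated.

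The second is that the resulting linear control loses a fixed fraction of the Gevrey radius. This loss is of infinite order, so a fixed point argument does not close. We use a Newton iteration with the weights $|k|^\alpha+\rho_n|k|^\beta$, where $\alpha<\beta<1$, in which the loss at each step is absorbed by decreasing $\rho_n$. Rapidly convergent schemes of this kind go back to Moser \cite{Moser}, and Nash--Moser arguments were combined with the return method by Beauchard \cite{Beauchard}.

Both arguments need $\alpha<1$. The critical case $\alpha=1$ is not covered, and we leave it as an open question; see \cite{HK} for the corresponding linear equation. We also note that our controls are not small when the data are small.

\subsection{Reductions and setup}\label{ss:setup}

To treat the two equations together, set
\[
K=I+\nabla\Lambda^{-2}\Div\quad\text{for \eqref{eq:NS}},\qquad
K=\nabla^\perp\Lambda^{-1}\quad\text{for \eqref{eq:SQG}}.
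\]
For \eqref{eq:NS}, $K$ is the Leray projector, and we write $g\equiv g'$ if $g-g'$ is the gradient of a periodic function, that is, if $K(g-g')=0$. For \eqref{eq:SQG}, the symbol $\equiv$ means equality. Both equations then read
\[
\partial_ty+Ky\cdot\nabla y+\nu\Lambda^\alpha y\equiv f .
\]
If $(y,f)$ solves
\begin{equation}\label{eq:rescaled}
\partial_ty+Ky\cdot\nabla y+\eps\nu\Lambda^\alpha y\equiv f,\qquad y(0)=\eps y_0,\qquad y(1)=\eps y_1,
\end{equation}
then $(\eps^{-1}y(t/\eps),\eps^{-2}f(t/\eps))$ solves the original equation and joins $y_0$ to $y_1$ in time $\eps$. For $\nu>0$, the theorem reduces to the next two statements.

\begin{proposition}[Control between Gevrey states]\label{prop:gevrey}
Let $y_0,y_1\in G^{1/\alpha}$ be states. For every sufficiently small $\eps>0$, the problem \eqref{eq:rescaled} has a solution with $y,f\in C([0,1];C^\infty)$ and with $\supp f$ a compact subset of $(0,1)\times\omega$.
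\end{proposition}

\begin{lemma}[Smoothing]\label{lem:smoothing}
Let $\nu>0$. For every $R>0$ there is $\tau>0$ such that each state with $\|y_0\|_{H^r}\leq R$ gives rise to an unforced solution $y\in C([0,\tau];H^r)$ with $y(t)\in G^{1/\alpha}$ for $0<t\leq\tau$. Solutions which are continuous in time with values in $H^r$ are unique.
\end{lemma}

Indeed, assume that \eqref{eq:goal} holds. Applying Lemma~\ref{lem:smoothing} from a time close enough to $T$, we get $y_1\in G^{1/\alpha}$. Conversely, let $y_1\in G^{1/\alpha}$. We let $y_0$ evolve freely for a time less than $T/3$, after which the state is in $G^{1/\alpha}$. By Proposition~\ref{prop:gevrey}, this state can be joined to $0$, and $0$ can be joined to $y_1$, each in a time less than $T/3$. Between these two phases the solution stays at $0$.

\subsection{Outline}

The proof has four steps, which occupy Sections~\ref{ss:one}--\ref{ss:four}.
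\begin{enumerate}
\item We construct a background flow, generated from inside $\omega$, which takes every point into $\omega$ (Lemma~\ref{lem:flow}), and we derive the equation for its perturbations (Lemma~\ref{lem:pert}). This already settles the inviscid case.
\item We prove exact controllability of the linearized equations near the background flow, with an arbitrarily small loss of Gevrey radius (Proposition~\ref{prop:linear}).
\item We deduce Proposition~\ref{prop:gevrey} by a Newton iteration.
\item We prove Lemma~\ref{lem:smoothing}.
\end{enumerate}

\section{Proof of Theorem~\ref{th:main}}

Fix $\beta$ and $s$ with
\[
\alpha<\beta<1/s<1 .
\]
Let $\cG$ be the Gevrey class of order $s$ on $\T^d$. It consists of the functions with $|\partial^\gamma g|\leq C^{|\gamma|+1}\gamma!^s$ for some $C$ and all multi-indices $\gamma$. Equivalently, $|\hat g(k)|\leq Ce^{-c|k|^{1/s}}$ for some $C,c>0$. A family is \emph{bounded} in $\cG$ if the constants can be chosen uniformly. The class $\cG$ contains cutoff functions and partitions of unity. Derivatives, products, and compositions of bounded families are bounded. The inverse of a $\cG$ diffeomorphism is of class $\cG$, and the flow of a $\cG$ vector field is of Gevrey order $s$ jointly in time and space; see \cite{Komatsu,RS}.

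The nonlocal operators which we need belong to the finite family
\[
\cP=\{I,\ \Lambda^\alpha,\ \partial_i\Lambda^{-1},\ \partial_i\partial_j\Lambda^{-2}:1\leq i,j\leq d\}.
\]
They preserve $\cG$, and they act on vectors componentwise. Each $P\in\cP\setminus\{I\}$ has the form
\begin{equation}\label{eq:kernel}
Pg(x)=\int_{\T^d}E_P(h)\bigl(g(x+h)-g(x)\bigr)\,dh,\qquad
|\partial^\gamma E_P(h)|\leq C^{|\gamma|+1}\gamma!\,|h|^{-d-\alpha-|\gamma|},
\end{equation}
where $|h|$ is the distance from $h$ to $0$ in $\T^d$. To see this, write these operators as constant multiples of
\[
\int_0^\infty(e^{t\Delta}-I)\frac{dt}{t^{1+\alpha/2}},\qquad
\int_0^\infty\partial_ie^{t\Delta}\frac{dt}{t^{1/2}},\qquad
\int_0^\infty\partial_i\partial_je^{t\Delta}\,dt .
\]
At the complex points $h+ih'$ with $|h'|\leq|h|/2$, the derivatives of order $j\leq2$ of the periodic heat kernel are bounded by $Ct^{-(d+j)/2}e^{-c|h|^2/t}$ for $t\leq1$. As $t\to\infty$, the kernel converges to a constant exponentially fast, together with its derivatives. Integration in $t$ and Cauchy's estimates give \eqref{eq:kernel}.

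\subsection{First step: the background flow}\label{ss:one}

For a ball $B$, we write $mB$ for the concentric ball with $m$ times the radius. The first lemma adapts the construction of \cite{Coron,Glass} to our two operators $K$.

\begin{lemma}[A flow through $\omega$]\label{lem:flow}
There is a finite sum $\bar y(t,x)$ of terms $\zeta(t)m(x)$, with $\zeta\in C_c^\infty(0,1)$, $m\in\cG$, and $\supp m\subset\omega$, such that the flow $\Phi_t$ of $v=K\bar y$ has the following properties.
\begin{enumerate}
\item[(i)] $\Phi_0=\Phi_1=\mathrm{id}$, and the maps $\Phi_t^{\pm1}$, $t\in[0,1]$, are bounded in $\cG$.
\item[(ii)] There are finitely many open balls $B_j$ of radius less than $1/2$ which cover $\T^d$, and non-degenerate compact intervals $I_j\subset(0,1)$, such that
\[
Q=\bigcup_j\bigl\{(t,\Phi_t(x)):t\in I_j,\ x\in\overline{4B_j}\bigr\}\subset(0,1)\times\omega .
\]
\end{enumerate}
\end{lemma}

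For \eqref{eq:NS}, the function $\bar y$ is vector-valued and need not be divergence-free. The same applies to the perturbations $w$ and $z$ below. Set
\begin{alignat*}{3}
&M_{ij}=\partial_iv_j,\qquad&&\cN(w)=Kw\cdot\nabla Kw\qquad&&\text{for \eqref{eq:NS}},\\
&M=0,&&\cN(w)=Kw\cdot\nabla w&&\text{for \eqref{eq:SQG}},
\end{alignat*}
and define
\begin{equation}\label{eq:E}
\cL_0=\partial_t+v\cdot\nabla+M,\qquad
\cE(w)=\cL_0w+\eps\nu\Lambda^\alpha(w+\bar y)+\cN(w).
\end{equation}
For \eqref{eq:NS}, this is the classical description of the velocity as a one-form transported modulo gradients, which is also used for control in \cite{HLZ}.

\begin{lemma}[The equation for the perturbation]\label{lem:pert}
Let $\nu\geq0$. Assume that $w,f\in C([0,1];H^r)$ satisfy
\begin{equation}\label{eq:pert}
\cE(w)\equiv f,\qquad w(0)=\eps y_0,\qquad w(1)=\eps y_1,
\end{equation}
and that $f$ has compact support in $(0,1)\times\omega$. Then \eqref{eq:rescaled} has a solution with a force compactly supported in $(0,1)\times\omega$. The solution and the force belong to $C([0,1];H^r)$, and to $C([0,1];C^\infty)$ if $w$ and $f$ do.
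\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:flow}]
Take a small ball $B$ with $\overline B\subset\omega$, and let
\[
V=\{Km:m\in\cG,\ \supp m\subset B\}.
\]
We claim that the values of the fields in $V$ span $\R^d$ at each $x\notin\overline B$. Otherwise, there is $\xi\neq0$ with $\xi\cdot Km(x)=0$ for all such $m$. Consider the convolution kernel of $(\xi\cdot\nabla)^2\Lambda^{-2}$ in the case \eqref{eq:NS}, where we take $m$ parallel to $\xi$, and the kernel of $\xi\cdot\nabla^\perp\Lambda^{-1}$ in the case \eqref{eq:SQG}. This kernel vanishes on $x-B$. By \eqref{eq:kernel}, it is analytic on the connected set $\T^d\setminus\{0\}$, so it is supported at the origin. Its Fourier coefficients are therefore given by a polynomial in $k$. They are bounded and vanish at $k=0$, so they vanish identically. This is impossible since $\xi\neq0$.

Consider the group generated by the flows of the fields in $V$. By the claim and the inverse function theorem, each orbit meets $\T^d\setminus\overline B$ in an open set. Since $\T^d\setminus\overline B$ is connected, it lies in a single orbit, and this orbit meets $\omega$. Hence for every $x\in\T^d$ there is an element $\phi$ of the group with $\phi(x)\in\omega$. By continuity and compactness, we obtain a finite cover by small balls $B_j$ and elements $\phi_j$ with $\phi_j(\overline{4B_j})\subset\omega$.

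The time-$\tau$ flow of $Km$ is produced on any given interval by the field $\zeta(t)Km$, where $\zeta$ is supported in that interval and $\int\zeta=\tau$. Using successive disjoint subintervals of $(0,1)$, we perform $\phi_1$, pause during an interval $I_1$, and perform $\phi_1^{-1}$. We then do the same for $\phi_2$, and so on. This gives (i) and (ii).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pert}]
For \eqref{eq:SQG}, the function $y=\bar y+w$ solves \eqref{eq:rescaled} with the force $f+\partial_t\bar y+Ky\cdot\nabla\bar y$.

For \eqref{eq:NS}, set $y=K(\bar y+w)=v+Kw$. The matrix
\[
\Omega_{ij}=\partial_jv_i-\partial_iv_j=\partial_j\bar y_i-\partial_i\bar y_j
\]
has compact support in $(0,1)\times\omega$, and
\[
y\cdot\nabla y=Mv+(v\cdot\nabla+M)Kw+\cN(w)+\Omega y .
\]
Now $Mv=\nabla|v|^2/2$, and $(v\cdot\nabla+M)\nabla\phi=\nabla(v\cdot\nabla\phi)$ for every function $\phi$. Since $Kw\equiv w$ and $v\equiv\bar y$, it follows that $y$ solves \eqref{eq:rescaled} with the force $f+\partial_t\bar y+\Omega y$.
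\end{proof}

For the rest of the paper, we fix a partition of unity $\chi_j\in\cG$ with $\supp\chi_j\subset B_j$, and smooth functions $\zeta_j(t)$ with $\supp\zeta_j\subset I_j$ and $\int\zeta_j=1$.

We can now treat \eqref{eq:SQG} with $\nu=0$. We solve a Cauchy problem near the background flow and follow the supports, as is done for the magnetic field in \cite{KNV}. Consider the coupled system
\[
\partial_tw^{(j)}+(v+Kw)\cdot\nabla w^{(j)}=0,\qquad w^{(j)}(0)=\eps\chi_jy_0,\qquad
w=\sum_j\Bigl(\int_t^1\zeta_j\Bigr)w^{(j)} .
\]
The usual $H^r$ estimate for transport equations gives $e'\leq C(1+e)e$ for $e=\sum_j\|w^{(j)}\|_{H^r}$. For small $\eps$, the standard local existence argument thus yields a solution of size $O(\eps)$ in $C([0,1];H^r)$. The flow of $v+Kw$ stays within $O(\eps)$ of $\Phi_t$. Therefore $w^{(j)}(t)$ is supported in a fixed compact subset of $\omega$ for $t\in I_j$, and \eqref{eq:pert} holds with $y_1=0$ and $f=-\sum_j\zeta_jw^{(j)}$.

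By Lemma~\ref{lem:pert} and rescaling, every state can be joined to $0$ in a time less than $T/2$. We apply this to $y_0$ and to $-y_1$. Reversing the second solution by the symmetry $(\theta,f)(t)\mapsto(-\theta,f)(T-t)$ and gluing the two through $0$, we obtain the last assertion of Theorem~\ref{th:main}.

\subsection{Second step: control of the linearized equations}\label{ss:two}

Fix $\sigma>0$. For a parameter $\rho\in[0,1]$, define
\[
W(k)=\sigma\bigl(|k|^\alpha+\rho|k|^\beta\bigr),\qquad k\in\R^d .
\]
Constants below may depend on $\sigma$, on the background flow, and on the indices of the norms. \emph{They never depend on $\rho$.} On $\Z^d$ we have $\sigma|k|^\alpha\leq W(k)\leq2\sigma|k|^\beta$. Moreover, for $k,l\in\R^d$ and $L>0$,
\begin{subequations}
\begin{align}
W(k+l)&\leq W(k)+W(l),\label{eq:W1}\\
W(Lk)&\leq\max(L,L^\alpha)\,W(k),\label{eq:W2}\\
|l|\,|W(k)-W(l)|&\leq|k-l|\,W(l).\label{eq:W3}
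\end{align}
\end{subequations}
The last inequality holds because $W(k)$ increases and $W(k)/|k|$ decreases with $|k|$. For $0\leq\lambda\leq1$, set
\[
\|g\|_\lambda=\|e^{\lambda W(D)}g\|_{L^2},\qquad
\tn{z}_\lambda=\sup_{0\leq t\leq1}\|z(t)\circ\Phi_t\|_\lambda .
\]
For $\lambda>0$, let $X_\lambda$ be the space of continuous functions on $[0,1]\times\T^d$ with $\tn z_\lambda<\infty$. It embeds in $C([0,1];C^\infty)$. By \eqref{eq:W1} and the Cauchy--Schwarz and Young inequalities, for $\lambda<\mu\leq1$ we have
\begin{equation}\label{eq:basic}
\sum_k\jb k^2e^{\lambda W(k)}|\hat g(k)|\leq C\|g\|_\mu,\qquad
\|gg'\|_\lambda\leq C\|g\|_\mu\|g'\|_\lambda,
\end{equation}
where $\jb k=(1+|k|^2)^{1/2}$. Since $\beta<1/s$, multiplication by a function in $\cG$ is bounded in each norm $\|\cdot\|_\lambda$, uniformly over bounded families.

We consider operators of the form
\begin{equation}\label{eq:L}
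\cL=\cL_0+A,\qquad A=b\cdot\nabla+\sum_{P\in\cP}c_PP,
\end{equation}
where $b(t,x)$ is a real vector field and the $c_P(t,x)$ are real matrices (scalars in the case \eqref{eq:SQG}). For coefficients in $X_\mu$, we write $\tn A_\mu=\tn b_\mu+\sum_P\tn{c_P}_\mu$. The main result of this step is the following.

\begin{proposition}[Linear control]\label{prop:linear}
Let $0<\lambda<\mu\leq1$. There are $\eps_0,C_0>0$, independent of $\rho$, with the following property. If $\tn A_\mu\leq\eps_0$, $F\in X_\mu$, and $\|\zin\|_\mu+\|\zout\|_\mu<\infty$, then there are $z,f\in X_\lambda$ such that
\[
\cL z+F=f,\qquad z(0)=\zin,\qquad z(1)=\zout,\qquad \supp f\subset Q,
\]
and
\begin{equation}\label{eq:cost}
\tn z_\lambda+\tn f_\lambda\leq C_0\bigl(\|\zin\|_\mu+\|\zout\|_\mu+\tn F_\mu\bigr).
\end{equation}
\end{proposition}

The proof rests on three lemmas. In all of them, $\Psi$ is a fixed $\cG$ diffeomorphism of $\T^d$ isotopic to the identity, constants may depend on $\Psi$, and
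\[
\Theta_t=\Phi_t\circ\Psi .
\]

\begin{lemma}[Composition]\label{lem:comp}
Let $\chi\in\cG$, and let $L$ be the maximum of the operator norm $|D\Psi|$ on $\supp\chi$. If $\lambda,\mu\in(0,1]$ satisfy $\max(L,L^\alpha)\lambda<\mu$, then
\[
\|\chi\,(g\circ\Psi)\|_\lambda\leq C\|g\|_\mu .
\]
\end{lemma}

When $L<1$, one may take $\lambda>\mu$. This is the gain of radius mentioned in the introduction.

\begin{lemma}[Nonlocal operators in new coordinates]\label{lem:conj}
For $P\in\cP$, the operator $P_tg=(P(g\circ\Theta_t^{-1}))\circ\Theta_t$ satisfies, uniformly in $t\in[0,1]$,
\begin{equation}\label{eq:matrix}
|\widehat{P_tg}(k)|\leq C\sum_le^{-c|k-l|^{1/s}}\jb l^\alpha|\hat g(l)| .
\end{equation}
\end{lemma}

In particular, $\|P_tg\|_\lambda\leq C\|g\|_\mu$ for $\lambda<\mu\leq1$. Taking $\Psi=\mathrm{id}$ and using \eqref{eq:basic} and the chain rule, we obtain
\begin{equation}\label{eq:calculus}
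\tn{Pz}_\lambda+\tn{\nabla z}_\lambda\leq C\tn z_\mu,\qquad
\tn{zz'}_\lambda\leq C\tn z_\mu\tn{z'}_\mu .
\end{equation}

Let $S_0(t,t')$ be the solution operator of $\cL_0z=0$ from time $t'$ to time $t$. Along each trajectory of $v$, this equation is a linear ordinary differential equation. Hence the support of $(S_0(t,t')g)\circ\Phi_t$ does not depend on $t$.

\begin{lemma}[Forward and backward Cauchy problem]\label{lem:cauchy}
Let $0<3\delta<\mu\leq1$. Assume that the coefficients of $A$ are continuous, and that
\[
a=\sup_t\Bigl(\|b(t)\circ\Theta_t\|_\mu+\sum_P\|c_P(t)\circ\Theta_t\|_\mu\Bigr)
\]
is sufficiently small, depending on $\delta$ and $\Psi$. Let $2\delta<\lambda\leq\mu-\delta$, $t'\in[0,1]$, and $\|g\circ\Theta_{t'}\|_\lambda<\infty$. Then the problem $\cL z=0$, $z(t')=g$ has a solution $z(t)=S(t,t')g$ on all of $[0,1]$, and
\begin{align}
\|(S(t,t')g)\circ\Theta_t\|_{\lambda-\delta}&\leq C\|g\circ\Theta_{t'}\|_\lambda,\label{eq:S}\\
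\|(S(t,t')g-S_0(t,t')g)\circ\Theta_t\|_{\lambda-2\delta}&\leq Ca\|g\circ\Theta_{t'}\|_\lambda .\label{eq:SS0}
\end{align}
The solution is unique among those with $\sup_t\|z(t)\circ\Theta_t\|_{\lambda'}<\infty$ for some $\lambda'>\delta$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:linear}]
\emph{Choice of parameters.} Put $\lambda_*=(\lambda+\mu)/2$, and let $x_j$ be the center of $B_j$. Choose $\psi_j\in\cG$ equal to $1$ on $2B_j$ and supported in $3B_j$. Choose $\tilde\chi_j\in\cG$ equal to $1$ on $3B_j$ and supported in $4B_j$. Define
\[
\Psi_j(x)=x-\eta\,\psi_j(x)(x-x_j).
\]
We fix $\eta\in(0,1/2)$ so small that the $\Psi_j$ are diffeomorphisms with $|D\Psi_j|,|D\Psi_j^{-1}|\leq L$, where $L\geq1$ satisfies $L\lambda<\lambda_*$ and $L\lambda_*<\mu$. Then we fix $\delta>0$ such that
\begin{equation}\label{eq:delta}
\delta<\lambda,\qquad \lambda+3\delta<\lambda_*,\qquad L(\lambda_*+4\delta)<\mu,\qquad (1-\eta)^\alpha(\lambda_*+3\delta)<\lambda_* .
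\end{equation}

If $\eps_0$ is small, Lemma~\ref{lem:cauchy} applies with $\Psi=\mathrm{id}$, and we denote its solution operator by $S$. The lemma also applies with $\Psi=\Psi_j$ and with $\lambda_*+4\delta$ in place of $\mu$, because Lemma~\ref{lem:comp} and the third condition in \eqref{eq:delta} give $a\leq C\eps_0$ in those coordinates.

\emph{Estimate of the leakage.} Let $\|g\|_{\lambda_*}<\infty$, and set $z^j(t)=S(t,0)(\chi_jg)$. We claim that
\begin{equation}\label{eq:leak}
\sup_t\bigl\|(1-\tilde\chi_j)\,(z^j(t)\circ\Phi_t)\bigr\|_{\lambda_*+\delta}\leq C\eps_0\|g\|_{\lambda_*}.
\end{equation}
The function $\chi_j\circ\Psi_j$ is supported in $(1-\eta)^{-1}B_j\subset2B_j$, where $D\Psi_j=(1-\eta)I$. By Lemma~\ref{lem:comp} and the last condition in \eqref{eq:delta},
\[
\|(\chi_jg)\circ\Psi_j\|_{\lambda_*+3\delta}\leq C\|g\|_{\lambda_*}.
\]
Apply Lemma~\ref{lem:cauchy} with $\Psi=\Psi_j$ to the datum $\chi_jg$. By \eqref{eq:S} and Lemma~\ref{lem:comp} for $\Psi_j^{-1}$, the solution it gives lies in $X_\lambda$, since $L\lambda<\lambda_*$. As $\lambda>\delta$, this solution equals $z^j$ by uniqueness. Thus \eqref{eq:SS0} yields
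\[
\bigl\|\bigl(z^j(t)-S_0(t,0)(\chi_jg)\bigr)\circ\Phi_t\circ\Psi_j\bigr\|_{\lambda_*+\delta}\leq C\eps_0\|g\|_{\lambda_*}.
\]
On the support of $1-\tilde\chi_j$, the map $\Psi_j$ is the identity and $(S_0(t,0)(\chi_jg))\circ\Phi_t$ vanishes. Multiplying by $1-\tilde\chi_j$, we obtain \eqref{eq:leak}.

\emph{Construction of the control.} With $z^j$ as above, define
\begin{align*}
f_g(t)&=\sum_j\zeta_j(t)\,(\tilde\chi_j\circ\Phi_t^{-1})\,z^j(t),\\
\mathcal Rg&=\sum_j\int_0^1\zeta_j(t)\,S(0,t)\bigl[(1-\tilde\chi_j\circ\Phi_t^{-1})\,z^j(t)\bigr]\,dt .
\end{align*}
The integrands here and below are continuous in time with values in $C^\infty$, by \eqref{eq:S}, compactness, and uniqueness. We have $\supp f_g\subset Q$ and $\tn{f_g}_{\lambda_*-\delta}\leq C\|g\|_{\lambda_*}$. Uniqueness gives $S(0,t)z^j(t)=\chi_jg$, and therefore
\begin{equation}\label{eq:parametrix}
\int_0^1S(0,t)f_g(t)\,dt=g-\mathcal Rg .
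\end{equation}
By \eqref{eq:leak} and \eqref{eq:S}, we have $\|\mathcal Rg\|_{\lambda_*}\leq C\eps_0\|g\|_{\lambda_*}\leq\frac12\|g\|_{\lambda_*}$ once $\eps_0$ is small. Hence the equation
\begin{equation}\label{eq:g}
g-\mathcal Rg=S(0,1)\zout-\zin+\int_0^1S(0,t)F(t)\,dt
\end{equation}
can be solved by a Neumann series. Since $\Phi_1=\mathrm{id}$, the bound \eqref{eq:S} gives
\[
\|g\|_{\lambda_*}\leq C\bigl(\|\zin\|_\mu+\|\zout\|_\mu+\tn F_\mu\bigr).
\]
Set $f=f_g$ and
\[
z(t)=S(t,0)\zin+\int_0^tS(t,t')(f-F)(t')\,dt' .
\]
Then $\cL z+F=f$ and $z(0)=\zin$. The estimate \eqref{eq:cost} follows from \eqref{eq:S}, because $\lambda_*-2\delta>\lambda$. Finally, $\lambda_*>4\delta$, so uniqueness gives $S(1,t')=S(1,0)S(0,t')$ on the functions involved. By \eqref{eq:parametrix} and \eqref{eq:g}, we conclude that $z(1)=S(1,0)S(0,1)\zout=\zout$.
\end{proof}

We now prove the three lemmas.

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
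Choose $L<L_1<L_2$ such that $\mu'=\max(L_2,L_2^\alpha)\lambda<\mu$. For $l\in\Z^d$, put $\varphi_l=\chi e^{il\cdot\Psi}$. We first show that
\begin{equation}\label{eq:phase}
|\hat\varphi_l(k)|\leq Ce^{-c|k|^{1/s}}\qquad\text{if }|k|\geq L_2|l| .
\end{equation}
We may assume that $|k|$ is large. Let $\xi=k/|k|$, $x\in\supp\chi$, and $n\geq1$. Denote by $\chi^{[n]}(\tau)$ and $\Psi^{[n]}(\tau)$ the Taylor polynomials of degree $n$ at $\tau=0$ of $\chi(x+\tau\xi)$ and of a lift of $\Psi(x+\tau\xi)$. For $1\leq j\leq n$, their $j$-th coefficients are bounded by
\[
C^{j+1}j!^{s-1}\leq C^{j+1}n^{(s-1)(j-1)},
\]
and the first coefficient of $\Psi^{[n]}$ has length at most $L$. Summing a geometric series, we find $c_0>0$, independent of $x$, $\xi$, and $n$, such that
\[
|\chi^{[n]}(\tau)|\leq C,\qquad|\Psi^{[n]}(\tau)-\Psi^{[n]}(0)|\leq L_1|\tau|
\qquad\text{for }\tau\in\mathbb C,\ |\tau|\leq c_0n^{1-s}.
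\]
Take $n=\lfloor(c_0|k|)^{1/s}\rfloor$, so that $n/|k|\leq c_0n^{1-s}$. The number $(\xi\cdot\nabla)^n\varphi_l(x)$ is the $n$-th derivative at $0$ of the entire function $\chi^{[n]}e^{il\cdot\Psi^{[n]}}$. Cauchy's estimate on the circle $|\tau|=n/|k|$ gives
\[
|\hat\varphi_l(k)|\leq|k|^{-n}\|(\xi\cdot\nabla)^n\varphi_l\|_{L^\infty}\leq C\,\frac{n!}{n^n}\,e^{nL_1/L_2}.
\]
Since $L_1<L_2$, Stirling's formula implies \eqref{eq:phase}.

We use \eqref{eq:W2} for the frequencies $|k|<L_2|l|$, and \eqref{eq:phase} with $\beta<1/s$ for the others. This gives
\[
\|\varphi_l\|_\lambda\leq e^{\lambda W(L_2l)}\|\chi\|_{L^2}+C\leq Ce^{\mu'W(l)} .
\]
Since $\chi\,(g\circ\Psi)=\sum_l\hat g(l)\varphi_l$, the lemma follows from \eqref{eq:basic}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conj}]
The case $P=I$ is trivial. Otherwise, lift $\Theta_t$ to $\R^d$ and change variables in \eqref{eq:kernel} to get
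\[
P_tg(x)=\int_{[-\pi,\pi]^d}\tilde E(x,h)\bigl(g(x+h)-g(x)\bigr)\,dh,
\]
where
\[
\tilde E(x,h)=E_P(\Delta_h(x))\det D\Theta_t(x+h),\qquad\Delta_h(x)=\Theta_t(x+h)-\Theta_t(x).
\]
The periodic functions $|h|^{-1}\Delta_h$ are bounded in $\cG$. Since $\Theta_t^{-1}$ is Lipschitz, the distance from $\Delta_h(x)$ to $2\pi\Z^d$ is at least $c|h|$. By \eqref{eq:kernel}, the derivative of order $\gamma$ of the function $\xi\mapsto|h|^{d+\alpha}E_P(|h|\xi)$ is therefore bounded by $C^{|\gamma|+1}\gamma!$ on the range of $|h|^{-1}\Delta_h$. By composition, the functions $|h|^{d+\alpha}\tilde E(\cdot,h)$ are bounded in $\cG$, uniformly in $h$ and $t$. Consequently, the $k$-th Fourier coefficient of $P_te^{il\cdot x}$ is at most
\[
Ce^{-c|k-l|^{1/s}}\int_{\R^d}\frac{|e^{il\cdot h}-1|}{|h|^{d+\alpha}}\,dh
\leq Ce^{-c|k-l|^{1/s}}|l|^\alpha
\]
in absolute value. The integral converges because $0<\alpha<1$.
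\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cauchy}]
Since $\partial_t\Theta_t=v\circ\Theta_t$, the equation for $Z(t)=z(t)\circ\Theta_t$ is
\begin{equation}\label{eq:Z}
\partial_tZ+\tilde MZ+\tilde AZ=0,\qquad\tilde A=\tilde b\cdot\nabla+\sum_P\tilde c_PP_t .
\end{equation}
Here $\tilde M=M\circ\Theta_t$ is bounded in $\cG$, while $\tilde b=(D\Theta_t)^{-1}(b\circ\Theta_t)$ and $\tilde c_P=c_P\circ\Theta_t$ satisfy $\|\tilde b\|_\mu+\sum_P\|\tilde c_P\|_\mu\leq Ca$. We use an energy estimate with a shrinking radius, as in \cite{LO}. Let
\[
\lambda(t)=\lambda-\delta|t-t'|,\qquad J=e^{\lambda(t)W(D)},\qquad Y=JZ .
\]

By \eqref{eq:W1}, \eqref{eq:W3}, and $|e^x-1|\leq|x|e^{|x|}$, we have
\[
|l|\,\bigl|e^{\lambda(t)(W(k)-W(l))}-1\bigr|\leq|k-l|\,e^{\lambda(t)W(k-l)}\,W(l).
\]
We combine this with \eqref{eq:matrix}, \eqref{eq:basic}, and the bounds $\jb l^\alpha\leq C(1+W(l))$ and $\lambda(t)\leq\mu-\delta$. It follows that the $(k,l)$ entry of $J\tilde AJ^{-1}-\tilde b\cdot\nabla$ in the Fourier basis is bounded by
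\[
\Gamma_t(k-l)\,(1+W(l)),\qquad\text{where}\quad\sum_n\jb n\,\Gamma_t(n)\leq Ca .
\]
Also, \eqref{eq:W1} gives
\[
1+W(l)\leq C\jb{k-l}\,(1+W(k))^{1/2}(1+W(l))^{1/2},
\]
and integration by parts gives $|(\tilde b\cdot\nabla Y,Y)_{L^2}|\leq Ca\|Y\|_{L^2}^2$. By Young's inequality,
\[
|(J\tilde AZ,Y)_{L^2}|\leq Ca\,\|(1+W(D))^{1/2}Y\|_{L^2}^2 .
\]
Hence, for $\pm(t-t')>0$,
\[
\pm\frac12\frac d{dt}\|Y\|_{L^2}^2+(\delta-Ca)\|W(D)^{1/2}Y\|_{L^2}^2\leq C\|Y\|_{L^2}^2 .
\]
If $Ca\leq\delta$, Gr\"onwall's inequality yields \eqref{eq:S}. The same computation holds for the Fourier--Galerkin truncations of \eqref{eq:Z}, and passing to the limit gives existence. With $\lambda=\delta$, it applies directly to any solution in the stated uniqueness class, which proves uniqueness.

Finally, let $Z_0(t)=(S_0(t,t')g)\circ\Theta_t$. The difference $Z-Z_0$ vanishes at $t'$ and solves
\[
(\partial_t+\tilde M)(Z-Z_0)=-\tilde AZ .
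\]
By \eqref{eq:basic} and Lemma~\ref{lem:conj}, we have $\|\tilde AZ\|_{\lambda-2\delta}\leq Ca\|Z\|_{\lambda-\delta}$. Thus \eqref{eq:SS0} follows from \eqref{eq:S} and Gr\"onwall's inequality.
\end{proof}

\subsection{Third step: the Newton iteration}\label{ss:three}

We first linearize \eqref{eq:E}. Given $w$, put $b=Kw$ and
\[
A_wz=b\cdot\nabla z+\eps\nu\Lambda^\alpha z+
\begin{cases}
Kz\cdot\nabla b+\sum_j(z-Kz)_j\nabla b_j&\text{for \eqref{eq:NS}},\\
Kz\cdot\nabla w&\text{for \eqref{eq:SQG}}.
\end{cases}
\]
Then
\begin{equation}\label{eq:taylor}
\cE(w+z)\equiv\cE(w)+(\cL_0+A_w)z+\cN(z).
\end{equation}
This is immediate for \eqref{eq:SQG}. For \eqref{eq:NS}, we write $z-Kz=\nabla\phi$ and use
\[
b\cdot\nabla Kz=b\cdot\nabla z+\sum_j\partial_j\phi\,\nabla b_j-\nabla(b\cdot\nabla\phi).
\]
In both cases $A_w$ has the form required in \eqref{eq:L}. If $0<q<\lambda<\mu<1$, then \eqref{eq:calculus}, used with intermediate indices, gives
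\begin{equation}\label{eq:nonlinear}
\tn{A_w}_\mu\leq C(\eps+\tn w_1),\qquad\tn{\cN(z)}_q\leq C\tn z_\lambda^2,
\end{equation}
with $C$ independent of $\rho$ and $\eps$.

\begin{proof}[Proof of Proposition~\ref{prop:gevrey}]
By Lemma~\ref{lem:pert}, it suffices to solve \eqref{eq:pert} with $w,f\in C([0,1];C^\infty)$ and $\supp f\subset Q$.

\emph{The weights.} Choose $\sigma>0$ such that $e^{4\sigma\Lambda^\alpha}y_i\in L^2$ for $i=0,1$. For $n\geq0$, let
\[
N_n=(3/2)^{n/\alpha},\qquad\rho_n=N_n^{\alpha-\beta},\qquad\kappa_n=\sigma N_n^\alpha=\sigma(3/2)^n .
\]
We write $W_n$, $\|\cdot\|_{\lambda,n}$, and $\tn\cdot_{\lambda,n}$ for the weight and the norms with $\rho=\rho_n$. Set $q=(1+\rho_1)/2<1$, and fix $\lambda$ and $\mu$ with $q<\lambda<\mu<1$. In terms of $\xi=|k|/N_n$,
\[
W_n(k)=\kappa_n(\xi^\alpha+\xi^\beta),\qquad W_{n+1}(k)=\kappa_n(\xi^\alpha+\rho_1\xi^\beta).
\]
Therefore $W_{n+1}\leq W_n$, and
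\[
W_{n+1}(k)-qW_n(k)=\frac{1-\rho_1}2\,\kappa_n(\xi^\alpha-\xi^\beta)\leq\frac{\kappa_n}2 .
\]
We thus have
\begin{equation}\label{eq:regain}
\tn z_{1,n+1}\leq\tn z_{1,n},\qquad\tn z_{1,n+1}\leq e^{\kappa_n/2}\tn z_{q,n}.
\end{equation}
The second inequality restores the radius lost in one step of the iteration.

\emph{The data.} Decompose $y_i=\sum_{n\geq0}y_i^{(n)}$, where $y_i^{(0)}$ contains the frequencies $|k|\leq1$, and $y_i^{(n)}$ contains those with $N_{n-1}<|k|\leq N_n$. On the spectrum of $y_i^{(n)}$, we have $W_n(k)\leq2\sigma|k|^\alpha$ and $\kappa_n\leq2\sigma|k|^\alpha+\sigma$. Moreover, the functions $(\Lambda^\alpha\bar y(t))\circ\Phi_t$ are bounded in $\cG$. Hence there is $C_1$ such that, for all $n$,
\begin{equation}\label{eq:data}
\|y_0^{(n)}\|_{1,n}+\|y_1^{(n)}\|_{1,n}\leq C_1e^{-\kappa_n},\qquad
\tn{\nu\Lambda^\alpha\bar y}_{1,0}\leq C_1e^{-\kappa_0}.
\end{equation}

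\emph{The iteration.} Start with $w_0=0$ and $F_0=\cE(0)=\eps\nu\Lambda^\alpha\bar y$. Given $w_n$ and $F_n$, we use Proposition~\ref{prop:linear} with $\rho=\rho_n$ to solve
\begin{equation}\label{eq:step}
(\cL_0+A_{w_n})z_n+F_n=f_n,\qquad z_n(0)=\eps y_0^{(n)},\qquad z_n(1)=\eps y_1^{(n)},\qquad\supp f_n\subset Q .
\end{equation}
Then we set $w_{n+1}=w_n+z_n$ and $F_{n+1}=\cN(z_n)$. We claim that, for small $\eps$, all these steps can be carried out, and that
\begin{subequations}
\begin{align}
\tn{F_n}_{1,n}&\leq C_1\eps e^{-\kappa_n},\label{eq:ind1}\\
\tn{z_n}_{\lambda,n}+\tn{f_n}_{\lambda,n}&\leq2C_0C_1\eps e^{-\kappa_n}.\label{eq:ind2}
\end{align}
\end{subequations}

For $n=0$, the bound \eqref{eq:ind1} is contained in \eqref{eq:data}. Assume that \eqref{eq:ind1} holds at the index $n$ and that \eqref{eq:ind2} holds at all smaller indices. By \eqref{eq:regain},
\[
\tn{w_n}_{1,n}\leq\sum_{i<n}\tn{z_i}_{1,i+1}\leq2C_0C_1\eps\sum_{i\geq0}e^{-\kappa_i/2}\leq C\eps .
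\]
So \eqref{eq:nonlinear} gives $\tn{A_{w_n}}_{\mu,n}\leq C\eps\leq\eps_0$ for small $\eps$. Proposition~\ref{prop:linear} then provides a solution of \eqref{eq:step}, and \eqref{eq:ind2} follows from \eqref{eq:cost}, \eqref{eq:data}, and \eqref{eq:ind1}. Using \eqref{eq:regain} and \eqref{eq:nonlinear} once more, we get
\[
\tn{F_{n+1}}_{1,n+1}\leq Ce^{\kappa_n/2}\tn{z_n}_{\lambda,n}^2\leq C\eps^2e^{-3\kappa_n/2}=C\eps^2e^{-\kappa_{n+1}} .
\]
This is \eqref{eq:ind1} at the index $n+1$, provided that $C\eps\leq C_1$. The two conditions on $\eps$ do not depend on $n$, so the claim is proved.

\emph{The limit.} By \eqref{eq:taylor} and \eqref{eq:step},
\begin{equation}\label{eq:partial}
\cE(w_n)\equiv F_n+\sum_{i<n}f_i .
\end{equation}
Since $W_n(k)\geq\sigma|k|^\alpha$, the bounds \eqref{eq:ind1}--\eqref{eq:ind2} also hold in the norms with $\rho=0$. Hence the series $w=\sum_nz_n$ and $f=\sum_nf_n$ converge in $C([0,1];C^\infty)$, and $F_n\to0$ in the same space. Passing to the limit in \eqref{eq:partial} in the sense of distributions, we obtain $\cE(w)\equiv f$. By \eqref{eq:step}, we also have $\supp f\subset Q$, $w(0)=\eps y_0$, and $w(1)=\eps y_1$.
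\end{proof}

\subsection{Fourth step: smoothing for the unforced equations}\label{ss:four}

Only Lemma~\ref{lem:smoothing} remains. Results of this type are known; see \cite{Li} for the supercritical SQG equation with data in critical spaces. We include a short proof which covers both equations, using the method of \cite{FT,LO}.

\begin{proof}[Proof of Lemma~\ref{lem:smoothing}]
Uniqueness follows from the $L^2$ estimate for the difference of two solutions, since $K$ is bounded on $L^2$ and $H^r\subset W^{1,\infty}$.

For existence, let $y$ be a Fourier--Galerkin approximation, and put
\[
m(k)=\jb k^re^{\nu t|k|^\alpha/2},\qquad Y=m(D)y .
\]
The field $Ky$ is divergence-free, and in \eqref{eq:NS} the pressure term is orthogonal to $Y$. Therefore
\[
\frac12\frac d{dt}\|Y\|_{L^2}^2+\frac\nu2\|\Lambda^{\alpha/2}Y\|_{L^2}^2=-\bigl([m(D),Ky\cdot\nabla]y,\,Y\bigr)_{L^2}.
\]
Write $n=k-l$. The mean value theorem and \eqref{eq:W1}, \eqref{eq:W3} with $\rho=0$ give
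\[
|l|\,|m(k)-m(l)|\leq Ce^{\nu t(|n|^\alpha+|l|^\alpha)/2}\Bigl(|n|\jb l^r+\jb n^r|l|+\nu t\,|n|\jb l^r|l|^\alpha\Bigr).
\]
In the last term we use $|l|^\alpha\leq|l|^{\alpha/2}(|k|^{\alpha/2}+|n|^{\alpha/2})$. Since $K$ is a bounded Fourier multiplier and $r-1>d/2$, Young's inequality yields
\[
\frac12\frac d{dt}\|Y\|_{L^2}^2+\frac\nu2\|\Lambda^{\alpha/2}Y\|_{L^2}^2
\leq C\|Y\|_{L^2}^3+C\nu t\,\|Y\|_{L^2}\|\Lambda^{\alpha/2}Y\|_{L^2}^2 .
\]
As long as $Ct\|Y\|_{L^2}\leq1/2$, the last term is absorbed by the left side. A continuity argument then gives $\tau=\tau(R)>0$ such that
\[
\|Y(t)\|_{L^2}\leq\frac{\|y_0\|_{H^r}}{1-CRt}\leq2R,\qquad0\leq t\leq\tau .
\]
Passing to the limit in the approximation, we obtain a solution which obeys the same bound and is weakly continuous in $H^r$. For $t>0$, the bound implies that $y(t)\in G^{1/\alpha}$ and that $y$ is continuous in $H^r$. It also gives $\limsup_{t\to0}\|y(t)\|_{H^r}\leq\|y_0\|_{H^r}$, which implies continuity at $t=0$.
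\end{proof}

In view of Section~\ref{ss:setup}, this completes the proof of Theorem~\ref{th:main}.

\end{document}
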